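\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oY}{\overline Y}

\begin{document}

\centerline{\Large\bf Boundaries of groups with convex median functions}

\bigskip\bigskip\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\footnotesize {\bf Abstract.} A $\cZ$-structure on a group is a compactification modeled on the visual compactification of a CAT(0) space. Bestvina (1996) asked which groups admit one. We construct equivariant $\cZ$-structures for all groups acting geometrically on a graph with $G^p$-connected medians, and for all groups acting metrically properly and coboundedly on a space with an equivariant conical bicombing. This answers the question for weakly systolic groups, groups acting on graphs with convex balls, bucolic groups, coarsely injective groups, and all hierarchically hyperbolic groups. It extends the theorems of Osajda and Przytycki (2009) on systolic groups and of Durham, Minsky, and Sisto (2025) on colorable hierarchically hyperbolic groups. The main step is a result about graphs of bounded degree: convexity of the median functions forces the distance to be jointly convex, up to an error $O(R^{15/16})$ at scale $R$.}

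\section{Introduction}
A CAT(0) space can be compactified by adding the endpoints of its geodesic rays. Bestvina and Mess \cite{BeMe} showed that the Rips complex of a hyperbolic group has a compactification with the same topological features, and that the boundary determines the cohomological dimension of the group. Bestvina \cite{Be} turned these features into the axioms of a \emph{$\cZ$-structure}, and Dranishnikov \cite{Dr} adapted them to groups with torsion. If the group acts on the compactification, one speaks of an \emph{$E\cZ$-structure}. For torsion-free groups, such a structure implies the Novikov conjecture \cite{FaLa}. Bestvina \cite[Section 3.1]{Be} asked whether every group with a finite classifying space has a $\cZ$-structure.

This question has been studied class by class. Positive answers are known for certain relatively hyperbolic groups \cite{Dah}, certain complexes of groups \cite{Ma}, and Baumslag--Solitar groups \cite{GuMoTi}. Among the groups defined by conditions from metric graph theory, they are known for systolic groups, by a detailed analysis of Osajda and Przytycki \cite{OsPr}, and for Helly groups \cite{CCGHO}. Danielski \cite{Dan} treated finite-dimensional spaces with suitable bicombings. Engel and Wulff \cite{EnWu} treated groups having both a finite classifying space and a coherent expanding combing; see also \cite{FuOg}. Recently, Durham, Minsky, and Sisto \cite{DMS} settled the case of colorable hierarchically hyperbolic groups, which include the mapping class groups. Not all hierarchically hyperbolic groups are colorable \cite{Hag}. All of them act metrically properly and coboundedly on injective spaces \cite{HHP}, but these spaces need not be locally compact, and the authors of \cite{DMS} report that they could not obtain their results from them. To our knowledge, the question was also open for the standard generalizations of systolic groups: weakly systolic groups \cite{ChOs}, groups acting on graphs with convex balls \cite{CCG}, and bucolic groups \cite{BCCGO}.

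The graphs underlying the last three classes share a property that comes from location theory. Bandelt and Chepoi \cite{BaCh} related the connectivity of the median sets of a graph to the convexity of its median functions. B\'en\'eteau, Chalopin, Chepoi, and Vax\`es \cite{BCCV} allowed steps of length $p$. They proved that all median sets of $G$ are connected in the power $G^p$ exactly when each median function is convex along some step-$p$ geodesic between any two vertices. They reduced this condition to a system of linear inequalities, and they verified it with $p=2$ for graphs with convex balls and for bucolic graphs. Their convexity is coarse in the length of the steps, but it is \emph{exact} in the values of the functions. This is the idea on which we build.

\subsection*{Our results}
We prove the following theorem; the definitions are given in Section \ref{s:def}.

\begin{theorem}\label{main}
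A group has an $E\cZ$-structure if it acts geometrically on
\begin{enumerate}[(i)]
\item a locally finite graph with $G^p$-connected medians, for some $p\ge 1$, or
\item a metric space with an equivariant conical bicombing.
\end{enumerate}
\end{theorem}

In (ii), the space may be neither locally compact nor finite-dimensional, and the bicombing need not be consistent. Theorem \ref{main} applies to all the open classes listed above (Corollary \ref{classes}). We do not answer Bestvina's question for arbitrary groups.

The proof has three steps. First, by linear programming duality, we replace the geodesics of \cite{BCCV}, which depend on the median function, by one path of probability measures along which \emph{all} median functions are convex. The distance between two such paths is then convex in each variable separately. Second, we show that it is almost jointly convex (Theorem \ref{joint}). The reason is that a slope measured over a single step takes boundedly many values, and exact convexity makes this slope valid at all scales. Third, we retract the simplex of probability measures onto a finite-dimensional space, and we compactify this space using the paths.

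Our paths are fractional versions of the straight geodesics of Descombes and Lang \cite{DeLa}, who proved joint convexity in spaces of finite combinatorial dimension. The proof of Lemma \ref{square} uses the contact sets of the Alexandrov--Bakelman--Pucci method \cite{CaCa}. The final compactification follows the pattern of \cite{OsPr,EnWu,DMS}. That cocompactness bounds the dimension of a boundary was shown by Moran \cite{Mo}.

\section{Definitions}\label{s:def}

\subsection{Spaces and groups}
An isometric action of a group $\Gamma$ on a metric space $(X,d)$ is \emph{geometric} if it is cobounded and if, for each bounded set $B$, only finitely many $g\in\Gamma$ satisfy $gB\cap B\neq\varnothing$. Finite groups have trivial $E\cZ$-structures, so we suppose that $\Gamma$ is infinite. Graphs are connected and carry their graph distance.

A \emph{conical bicombing} on $X$ is a map $\sigma:X\times X\times[0,1]\to X$ such that $\sigma(x,y,\cdot)$ is a constant speed geodesic from $x$ to $y$ and
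\begin{equation}\label{conical}
d(\sigma(x,y,t),\sigma(x',y',t))\le(1-t)d(x,x')+t\,d(y,y').
\end{equation}

Throughout, $V$ is the vertex set in case (i) of Theorem \ref{main} and an orbit of $\Gamma$ in case (ii). In both cases we call its elements \emph{vertices}. The balls $B_r(v)$ of $V$ have cardinality bounded in terms of $r$, and $\Gamma$ acts on $V$ with finite stabilizers and finitely many orbits. We fix $o\in V$ and write $d_v=d(v,\cdot)$, $|v|=d(o,v)$, and $t_+=\max\{t,0\}$.

A compact metrizable space is an \emph{ER} if it is a retract of some $\R^n$; equivalently, if it is a finite-dimensional contractible absolute neighborhood retract (ANR). An \emph{$E\cZ$-structure} on $\Gamma$ is a compact ER $\oY$, together with a closed subset $\partial Y$ with complement $Y$, such that:
\begin{enumerate}[(Z1)]
\item there is a homotopy $H_\tau:\oY\to\oY$ with $H_0=\mathrm{id}$ and $H_\tau(\oY)\subseteq Y$ for all $\tau>0$;
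\item $\Gamma$ acts properly and cocompactly on $Y$, preserving a proper metric;
\item for every compact $K\subseteq Y$, the diameter of $gK$ in $\oY$ tends to $0$ as $g$ leaves the finite subsets of $\Gamma$;
\item the action extends to an action on $\oY$ by homeomorphisms.
\end{enumerate}

\subsection{Profiles and median functions}
A \emph{profile} is a finitely supported probability measure on $V$. We denote by $\cP(W)$ the simplex of profiles supported in $W\subseteq V$, and by $\delta_v$ the Dirac measure at $v$. For a signed measure $\mu$ with finite first moment, put
\[F_\mu(x)=\sum_v\mu(v)\,d(v,x).\]
If $\mu$ is a profile, then $F_\mu$ is its \emph{median function}, and we set $Q(\mu)=\sum_{u,v}\mu(u)\mu(v)\,d(u,v)^2$.

A graph $G$ has \emph{$G^p$-connected medians} if the set of minima of every median function is connected in the graph $G^p$, in which vertices at distance at most $p$ are adjacent. A \emph{$p$-geodesic} is a sequence $u=w_0,w_1,\dots,w_k=v$ of distinct vertices lying in this order on a $(u,v)$-geodesic, with $d(w_i,w_{i+1})\le p$. We will use the following result, which holds for finite and infinite graphs.

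\begin{theorem}[\cite{BCCV}]\label{source}
A graph has $G^p$-connected medians if and only if, for every profile $\mu$ and all vertices $u,v$, there is a $p$-geodesic $(w_i)$ from $u$ to $v$ along which $F_\mu(w_i)$ is a convex function of $d(u,w_i)$.
\end{theorem}

Two vertices $x,x'$ of a graph have the same \emph{germ} on a finite set $W$ if $d_x-d_{x'}$ is constant on $W$. Since distances are integers, there are at most $(2\diam W+1)^{|W|}$ germs on $W$. If $\Delta$ is a signed measure on $W$ of total mass $0$, then $F_\Delta(x)$ depends only on the germ of $x$.

\subsection{Centers and straight paths}
Put $\theta=15/16$. In both cases of Theorem \ref{main}, we will verify the following two conditions for some constants $C\ge0$ and $0<k<1$.
\begin{itemize}
\item \emph{Center condition} (C): for every profile $\mu$ there is a vertex $b$ with
\[\Big(\sum_v\mu(v)\,d(b,v)^2\Big)^{1/2}\le k\sqrt{Q(\mu)}+C.\]
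\item \emph{Straightness condition} (S): there is a $\Gamma$-invariant family $\cS$ of maps $\gamma:[0,n]\to V$, where $n=d(\gamma(0),\gamma(n))$, which joins any two vertices and has the following properties. For all $\gamma,\gamma'\in\cS$, all admissible $s,t,t'$, and all $\lambda\in[0,1]$,
\begin{gather}
\big|d(\gamma(s),\gamma(t))-|s-t|\big|\le C,\label{S1}\\
d(\gamma(\lambda t),\gamma'(\lambda t'))\le(1-\lambda)\,d(\gamma(0),\gamma'(0))+\lambda\, d(\gamma(t),\gamma'(t'))+C(1+t+t')^\theta.\label{S2}
\end{gather}
\end{itemize}

\section{Fractional convexity in graphs with $G^p$-connected medians}\label{s:graphs}
In this section, $G$ is a graph of bounded degree with $G^p$-connected medians. We first dualize Theorem \ref{source}. Then we deduce condition (C) and construct the paths for condition (S).

\subsection{Fractional steps}
\begin{lemma}\label{step}
For vertices $u\ne v$ at distance $n$, there is $m_{uv}\in\cP(B_p(u))$ with
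\[F_{m_{uv}}\le\Big(1-\frac1n\Big)d_u+\frac1n\,d_v.\]
\end{lemma}

\begin{proof}
Consider the zero-sum game in which the minimizer chooses $w\in B_p(u)$, the maximizer chooses $x\in V$, and the payoff is $d(w,x)-(1-\frac1n)d(u,x)-\frac1nd(v,x)$. The game is finite, because only the germ of $x$ on $B_p(u)\cup\{v\}$ matters. Let the profile $\pi$ be a mixed strategy of the maximizer. By Theorem \ref{source}, some vertex $w$ with $1\le j:=d(u,w)\le p$ satisfies $F_\pi(w)-F_\pi(u)\le\frac jn(F_\pi(v)-F_\pi(u))$. So the reply $(1-\frac1j)\delta_u+\frac1j\delta_w$ has nonpositive payoff. The minimax theorem gives the result.
\end{proof}

Put $\Delta_{uv}=n\,m_{uv}-(n-1)\delta_u-\delta_v$ and $\Delta_{uu}=0$. This signed measure has total mass $0$, it is nonnegative outside $\{u,v\}$, and $F_{\Delta_{uv}}\le0$. For $u\neq v$ we have
\begin{equation}\label{Delta}
F_{\Delta_{uv}}(x)=n\big(F_{m_{uv}}(x)-d(u,x)\big)-d(v,x)+d(u,x).
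\end{equation}

For a probability measure $\mu$ with finite first moment, let $K(\mu)$ be the set of all probability measures $\nu$ on $V$ with $F_\nu\le F_\mu$. This set is tight by Markov's inequality and closed by Fatou's lemma, so it is compact in $\ell^1(V)$. Fix numbers $\epsilon_x>0$ with $\sum_x\epsilon_x(1+|x|)<\infty$, and put $\Phi(\nu)=\sum_x\epsilon_xF_\nu(x)$. Being lower semicontinuous, $\Phi$ attains its minimum on $K(\mu)$. Let $M_0=\max_u|B_p(u)|$ and $\rho_0=pM_0$.

\begin{lemma}\label{support}
If $\nu$ minimizes $\Phi$ on $K(\mu)$, then $\diam\supp\nu\le\rho_0$.
\end{lemma}

\begin{proof}
Suppose that $u,v\in\supp\nu$ and $n=d(u,v)>\rho_0$, and write $m=m_{uv}$. Lemma \ref{step} gives $F_m(u)\le1$ and $F_m(v)\le n-1$, hence $F_m(u)=1$. So some $x\in B_p(u)$ satisfies $m(x)d(u,x)\ge1/M_0$. By the triangle inequality,
\[F_m(x)-d(u,x)\le\sum_{w\ne x}m(w)d(w,u)-m(x)d(u,x)\le1-2/M_0.\]
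Since $d(v,x)-d(u,x)\ge n-2p$, equality \eqref{Delta} yields $F_{\Delta_{uv}}(x)\le2p-2n/M_0<0$. For small $t>0$, the measure $\nu+t\Delta_{uv}$ therefore belongs to $K(\mu)$ and has a smaller value of $\Phi$, a contradiction.
\end{proof}

\subsection{Centers}
The next lemma holds in any metric space, and we will use it again in Section \ref{s:conical}.

\begin{lemma}\label{variance}
Let $0<k_0<1$ and $k=(1-(1-k_0)^2/4)^{1/2}$. If $\mu$ is a profile and $f$ is a function with $0\le f\le F_\mu$ and $\int f\,d\mu\le k_0\sqrt{Q(\mu)}$, then $\int f^2d\mu\le k^2Q(\mu)$.
\end{lemma}

\begin{proof}
All integrals are taken with respect to $\mu$. Write $F=F_\mu$, $Q=Q(\mu)$, $S=\int F\le\sqrt Q$, and $\tau=(Q-\int F^2)^{1/2}$. Expanding the square gives
\[0\le\iint\big(d(u,v)-F(u)-F(v)+S\big)^2=Q-2\int F^2+S^2.\]
Hence $\int(F-S)^2\le\tau^2$, and
\[\int f^2\le\int fF=S\int f+\int f(F-S)\le k_0Q+\tau\sqrt Q.\]
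This suffices if $\tau\le(1-k_0)\sqrt Q/2$, because $(1+k_0)/2\le k^2$. Otherwise, use $\int f^2\le\int F^2=Q-\tau^2$.
\end{proof}

\begin{proposition}\label{graphC}
The graph $G$ satisfies {\rm(C)}.
\end{proposition}

\begin{proof}
Let $\mu$ be a profile, and let $\nu$ minimize $\int F_\nu\,d\mu$ on $K(\mu)$. Replacing $\nu$ by a minimizer of $\Phi$ on $K(\nu)$, we may suppose that $\diam\supp\nu\le\rho_0$. Consider
\[\nu'=(1-t)\nu+t\mu+t\sum_{u,v}\nu(u)\mu(v)\Delta_{uv}.\]
The term $t\mu$ cancels the contributions of the terms $-\delta_v$, and all other negative contributions lie in $\supp\nu$. So $\nu'\in K(\mu)$ for small $t>0$. By the choice of $\nu$,
\begin{equation}\label{firstorder}
\int F_\nu\,d\mu\le\sum_u\nu(u)\sum_{v,x}\mu(v)\mu(x)\big(d(v,x)+F_{\Delta_{uv}}(x)\big).
\end{equation}

Fix $u$, and write $v\equiv x$ if $v$ and $x$ have the same germ on $B_p(u)$. If $v\equiv x$ and $v\neq u$, then $F_{m_{uv}}(x)-d(u,x)=F_{m_{uv}}(v)-d(u,v)\le-1$. By \eqref{Delta},
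\[d(v,x)+F_{\Delta_{uv}}(x)\le d(u,x)-d(u,v),\]
and this also holds for $v=u$. The right-hand side is antisymmetric in $v,x$, so the pairs $v\equiv x$ contribute at most $0$ to the inner sum in \eqref{firstorder}. Let $M_1\ge2$ bound the number of germs on a ball of radius $p$. The remaining pairs have total weight at most $1-1/M_1$. By the Cauchy--Schwarz inequality and $F_{\Delta_{uv}}\le0$, they contribute at most $k_0\sqrt{Q(\mu)}$, where $k_0=\sqrt{1-1/M_1}$.

Thus Lemma \ref{variance} applies to $f=F_\nu$. Any $b\in\supp\nu$ satisfies $d_b\le F_\nu+\rho_0$, and (C) follows.
\end{proof}

\subsection{Straight paths}
Let $n=d(u,v)$. A sequence of profiles $\mu_0=\delta_u,\mu_1,\dots,\mu_n=\delta_v$ is \emph{straight} if each support has diameter at most $\rho_0$ and, for every vertex $x$, the sequence $F_{\mu_i}(x)$ is convex in $i$.

\begin{lemma}\label{straight}
Any two vertices are joined by a straight sequence.
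\end{lemma}

\begin{proof}
Let $I=\{w:d(u,w)+d(w,v)=n\}$, a finite set. If $\mu\in\cP(I)$ and $\nu\in K(\mu)$, then $F_\nu(u)+F_\nu(v)\le n$, so $\nu\in\cP(I)$. For $\mu,\nu\in\cP(I)$, the condition $F_\nu\le F_\mu$ is a finite system of linear inequalities, one for each germ on $I$. Hence the set $A(\mu)$ of minimizers of $\Phi$ on $K(\mu)$ is the solution set of a feasible linear program whose right-hand side is linear in $\mu$. The value of this program is continuous in $\mu$, so $A$ has nonempty convex values and a closed graph.

By Kakutani's fixed point theorem, there are $\mu_1,\dots,\mu_{n-1}\in\cP(I)$ such that $\mu_i\in A(\frac12(\mu_{i-1}+\mu_{i+1}))$ for $0<i<n$. This sequence is straight by Lemma \ref{support}.
\end{proof}

Extend a straight sequence to a map $t\mapsto\mu_t$ on $[0,n]$ by linear interpolation. Then $F_{\mu_t}(x)$ is convex in $t$. A \emph{straight path} is any map $\gamma$ with $\gamma(t)\in\supp\mu_t$ for all $t$. Let $\cS$ be the family of all straight paths. It is invariant under the automorphisms of $G$.

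By convexity, $F_{\mu_i}(u)\le i$ and $F_{\mu_i}(v)\le n-i$. Let $x\in\supp\mu_i$. Then $d(u,x)\le i+\rho_0$, $d(v,x)\le n-i+\rho_0$, and $F_{\mu_i}(x)\le\rho_0$. Convexity on $[i,n]$ gives $F_{\mu_j}(x)\le j-i+\rho_0$ for $j\ge i$. These inequalities imply \eqref{S1}. They also show that
\begin{equation}\label{rho1}
\diam(\supp\mu_i\cup\supp\mu_{i+1})\le\rho_1:=2\rho_0+1.
\end{equation}

\section{From separate to joint convexity}\label{s:joint}
In this section, we prove that straight paths satisfy \eqref{S2}. Convexity in each variable is not enough for this, as the function $x+y-2xy$ shows. The additional information is that there are few slopes.

\begin{lemma}\label{square}
Let $g:[0,1]^2\to\R$ be convex and $1$-Lipschitz in each variable, and let $e>0$. Suppose that for each $x\in(0,1)$ there is a set $A_x$ of at most $M$ real numbers with the following property: for every $y\in[0,1]$, some $\alpha\in A_x$ satisfies
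\begin{equation}\label{subgradient}
g(x',y)\ge g(x,y)+\alpha(x'-x)-e\quad\text{for all }x'\in[0,1].
\end{equation}
Then $g(\lambda,\lambda)\le(1-\lambda)g(0,0)+\lambda g(1,1)+100Me^{1/16}$ for all $\lambda\in[0,1]$.
\end{lemma}

\begin{proof}
After subtracting an affine function of $x$, we may suppose that $g(0,0)=g(1,1)=0$. Now $g$ is $3$-Lipschitz in $x$ and $1$-Lipschitz in $y$, so $g\le4$, and we may suppose that $e\le1$. Let $g(\lambda,\lambda)=30\eta>0$; thus $\eta<1$. Put
\[A=4/\eta^2,\qquad\psi(x,y)=A(x-y)^2-\eta x^2.\]
Let $K$ be the set of points at which $g(x,y)-\psi(x,y)-ax-by$ attains its maximum on the square for some $(a,b)\in[-\eta,\eta]^2$. This set is compact. We bound its area $|K|$ from below and from above.

Let $z=(x,y)\in K$. Comparison with $(\lambda,\lambda)$ gives $g(z)-A(x-y)^2\ge25\eta$. Hence $|x-y|\le\eta$ and $25\eta\le3x+y\le4x+\eta$, so $x\ge6\eta$. Similarly, $x\le1-6\eta$. Thus $z$ is at distance at least $5\eta$ from the boundary of the square. Since $g$ is convex in each variable and is touched from above by a quadratic polynomial, its partial derivatives exist at $z$, and $\nabla g(z)=\nabla\psi(z)+(a,b)$. For $|h|,|l|\le5\eta$ we have
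\begin{equation}\label{touch}
g(x+h,y+l)\le g(z)+g_x(z)h+g_y(z)l+A(h-l)^2-\eta h^2.
\end{equation}

\begin{claim}\label{lower}
$|K|\ge\eta^6/900$.
\end{claim}

\begin{proof}
By convexity, $g(x+h,y+l)\ge2g(x,y+l)-g(x-h,y+l)$ and $g(x,y+l)\ge g(z)+g_y(z)l$. Together with \eqref{touch}, this shows that $g(x+h,y+l)$ differs from its first-order expansion at $z$ by at most $2A(h^2+l^2)$.

If $z,z'\in K$ are at Euclidean distance $r\le\eta$, their expansions therefore differ by at most $10Ar^2$ on the disk of radius $r$ around $z'$. So $|\nabla g(z)-\nabla g(z')|\le10Ar$. This also holds for $r>\eta$, because $|\nabla g|\le\sqrt{10}$. Since $\nabla\psi$ is $5A$-Lipschitz, $\nabla g-\nabla\psi$ is a $15A$-Lipschitz map from $K$ onto $[-\eta,\eta]^2$. Hence $4\eta^2\le(15A)^2|K|$.
\end{proof}

\begin{claim}\label{upper}
$|K|\le5M\sqrt e/\eta^2$.
\end{claim}

\begin{proof}
Suppose that $z=(x,y)$ and $z'=(x,y+h)$ belong to $K$ and satisfy \eqref{subgradient} with the same $\alpha$. Then $|h|\le2\eta$. Comparing \eqref{subgradient} and \eqref{touch} at the points $(x\pm\sqrt{e/A},y)$, we get $|\alpha-g_x(z)|\le2\sqrt{Ae}=4\sqrt e/\eta$. Now apply \eqref{subgradient} at $z'$, and then convexity in $y$ at $z$:
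\[g(x+h,y+h)\ge g(z')+\alpha h-e\ge g(z)+g_y(z)h+g_x(z)h-4\sqrt e\,|h|/\eta-e.\]
By \eqref{touch} with $l=h$, it follows that $\eta h^2\le4\sqrt e\,|h|/\eta+e$, whence $|h|\le5\sqrt e/\eta^2$. So each vertical section of $K$ is covered by $M$ sets of diameter at most $5\sqrt e/\eta^2$. Fubini's theorem concludes the proof.
\end{proof}

The two claims give $\eta^8\le4500M\sqrt e$, and therefore $30\eta\le100Me^{1/16}$.
\end{proof}

\begin{theorem}\label{joint}
In a graph of bounded degree with $G^p$-connected medians, the straight paths satisfy {\rm(S)}. The constant $C$ depends only on $p$ and on the maximum degree.
\end{theorem}

\begin{proof}
Only \eqref{S2} remains to be proved. Let $\gamma,\gamma'$ come from the straight sequences $\mu,\mu'$, and put $R=1+t+t'$. For a vertex $w$ and $x,y\in[0,1]$, define
\[h_w(x)=\frac{F_{\mu_{xt}}(w)}{\rho_1R},\qquad g(x,y)=\sum_w\mu'_{yt'}(w)\,h_w(x).\]
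Each $h_w$ is convex, and it is $1$-Lipschitz by \eqref{rho1}. By the symmetry between $\mu$ and $\mu'$, the function $g$ is convex and $1$-Lipschitz in each variable.

Fix $x\in(0,1)$ and let $i=\lfloor xt\rfloor$. If $t>0$, the right derivative of $h_w$ at $x$ equals
\[\frac{t}{\rho_1R}\,F_{\mu_{i+1}-\mu_i}(w).\]
By \eqref{rho1}, it depends only on the germ of $w$ on a set of diameter at most $\rho_1$. So it takes at most $M$ values, where $M$ depends only on $p$ and on the degree. Let $A_x$ be the set of these values; if $t=0$, let $A_x=\{0\}$.

Given $y$, take $w=\gamma'(yt')$. Then $|h_w-g(\cdot,y)|\le1/R$. Since $h_w$ is convex, its right derivative at $x$ satisfies \eqref{subgradient} with $e=2/R$. Finally, $\rho_1Rg(x,y)$ differs from $d(\gamma(xt),\gamma'(yt'))$ by at most $2\rho_1$. Hence Lemma \ref{square} gives \eqref{S2}.
\end{proof}

\begin{remark}
This proof needs the exactness of Theorem \ref{source}. If median functions were convex only up to an additive constant, a slope measured over one step would say nothing about the scale $R$.
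\end{remark}

\section{Spaces with conical bicombings}\label{s:conical}
In this section, $\Gamma$ acts geometrically on a space $X$ with an equivariant conical bicombing $\sigma$. We fix $c>0$ such that every point of $X$ is within distance $c$ of $V$. Median functions are again convex. Indeed, \eqref{conical} with $x'=y'$ gives
\begin{equation}\label{takahashi}
d_{\sigma(x,y,t)}\le(1-t)d_x+t\,d_y.
\end{equation}
By induction on the size of the support, every finitely supported probability measure $\nu$ on $X$ has a point $x$ with $d_x\le F_\nu$.

\begin{proposition}\label{conicalC}
The orbit $V$ satisfies {\rm(C)}.
\end{proposition}

\begin{proof}
We adapt the proof of Proposition \ref{graphC}. Let $\mu$ be a profile and $Q=Q(\mu)$. If $\sqrt Q\le8c$, then some $b\in\supp\mu$ satisfies (C) with $C=8c$. Otherwise, put $t=8c/\sqrt Q$ and $K=\{x\in X:d_x\le F_\mu\}\ne\varnothing$, and let $\iota$ be the infimum of $F_\mu$ on $K$.

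Let $x\in K$; then $F_\mu(x)\le\int F_\mu\,d\mu\le\sqrt Q$. For $v\in\supp\mu$, put $w_v=\sigma(x,v,t)$, and choose a vertex $a_v$ within distance $c$ of $w_v$. The vertices $v$ with $d(x,v)\le2\sqrt Q$ have total weight at least $1/2$, and they satisfy $d(x,a_v)\le17c$. Let $M$ bound the number of vertices in a ball of $X$ of radius $17c$. Then the pairs $(v,z)$ with $a_v=a_z$ have total weight $P\ge1/(4M)$.

Choose $x'$ with $d_{x'}\le\sum_v\mu(v)d_{w_v}$. By \eqref{takahashi}, $x'\in K$. If $a_v=a_z$, then $d(w_v,z)\le(1-t)d(x,z)+2c$. For the other pairs, we use \eqref{takahashi} and the Cauchy--Schwarz inequality. This yields
\[F_\mu(x')\le(1-t)F_\mu(x)+t\sqrt{(1-P)Q}+2cP\le(1-t)F_\mu(x)+t(1-P/4)\sqrt Q.\]
Taking the infimum over $x$, we get $\iota\le(1-\frac1{16M})\sqrt Q$. So Lemma \ref{variance} applies to $f=d_x$ for some $x\in K$, with $k_0=1-\frac1{32M}$. A vertex within distance $c$ of $x$ satisfies (C).
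\end{proof}

A part of a $\sigma$-geodesic need not be a $\sigma$-geodesic, so these paths may violate \eqref{S2}. We use instead the limit of many small contractions.

\begin{proposition}\label{conicalS}
The orbit $V$ satisfies {\rm(S)}.
\end{proposition}

\begin{proof}
For a vertex $u$ and an integer $N\ge1$, let $h_{u,N}(x)=\sigma(u,x,e^{-1/N})$. Iterating \eqref{conical} gives
\begin{equation}\label{iterate}
d\big(h_{u,N}^j(x),h_{u',N}^j(x')\big)\le(1-e^{-j/N})\,d(u,u')+e^{-j/N}d(x,x').
\end{equation}
Let $v$ be a vertex and $n=d(u,v)$. The points $h_{u,N}^j(v)$, $j\ge0$, lie in this order on a geodesic from $v$ to $u$, at distance $ne^{-j/N}$ from $u$. For $0<t\le n$, put $x_N(t)=h_{u,N}^{j}(v)$ with $j=\lfloor N\log(n/t)\rfloor$. As $N\to\infty$, we have $d(x_N(s),x_N(t))\to|s-t|$ and $d(u,x_N(t))\to t$. Moreover, for $0<\lambda\le1$ and $j=\lfloor N\log(1/\lambda)\rfloor$, the distance from $h_{u,N}^j(x_N(t))$ to $x_N(\lambda t)$ tends to $0$.

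Fix a nonprincipal ultrafilter on the positive integers. Let $\cS$ consist of all maps $\gamma:[0,n]\to V$ from $u$ to $v$ such that, for each $t>0$, we have $d(\gamma(t),x_N(t))\le c$ for almost all $N$. Such maps exist because the balls of $V$ are finite, and $\cS$ is $\Gamma$-invariant. Passing to the limit gives \eqref{S1}, and \eqref{iterate} gives \eqref{S2} with error at most $4c$.
\end{proof}

\section{Construction of the boundary}\label{s:boundary}
The goal of this section is the following criterion. Together with Propositions \ref{graphC}, \ref{conicalC}, \ref{conicalS} and Theorem \ref{joint}, it proves Theorem \ref{main}.

\begin{theorem}\label{criterion}
If $V$ satisfies {\rm(C)} and {\rm(S)}, then $\Gamma$ has an $E\cZ$-structure.
\end{theorem}

\subsection{A finite-dimensional retract}
The profiles whose support has diameter at most $\rho$ form the \emph{Rips complex} $\cP_\rho$, with the $\ell^1$-topology. It is locally finite and finite-dimensional, and $\Gamma$ acts on it properly and cocompactly. For a profile $\mu$, put
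\[q(\mu)=\sqrt{1+Q(\mu)},\qquad D_\mu(v)=\Big(1+\sum_u\mu(u)\,d(u,v)^2\Big)^{1/2}.\]
Then $F_\mu\le D_\mu$, $q(\mu)^2=\sum_v\mu(v)D_\mu(v)^2$, and $d(u,v)\le D_\mu(u)+D_\mu(v)$.

\begin{proposition}\label{retract}
Suppose that {\rm(C)} holds. Then there are constants $\rho,A_0$, a closed $\Gamma$-invariant set $Y\subseteq\cP_\rho$, and an equivariant retraction $\beta:\cP(V)\to Y$, continuous on each finite simplex, such that $F_{\beta(\mu)}\le F_\mu+A_0\,q(\mu)$ for all $\mu$.
\end{proposition}

\begin{proof}
We let the mass flow towards the centers, and we empty distant vertices in finite time. Write $q,D$ for $q(\mu),D_\mu$, and put $a=C+3$. Let $T=T(\mu)$ be the profile proportional to the weights $(kq+a-1-D(b))_+$, $b\in V$. By (C), one of these weights is at least $1$, so $T$ is Lipschitz on each finite simplex. Every $b\in\supp T$ satisfies
\begin{equation}\label{target}
D(b)\le kq+a-1\le aq.
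\end{equation}
Put $\chi_v=\min\{1,(D(v)/q-2a)_+\}$ and consider the differential equation
\begin{equation}\label{ode}
\dot\mu=\sum_vc_v(\mu)\,(T-\delta_v),\qquad c_v(\mu)=\mu(v)+\chi_v\sqrt{\mu(v)}.
\end{equation}

\emph{Estimates.} Let $\Lambda_x=F_\mu(x)+q$, and note that $\dot q=\sum_v\dot\mu(v)D(v)^2/q$. The right-hand side of \eqref{ode} is the sum of $T-\mu$ and of nonnegative multiples of the vectors $T-\delta_v$ with $D(v)\ge2aq$. By \eqref{target}, the derivative of $q$ along such a vector is at most $-\frac34D(v)^2/q\le-3D(v)$. The derivative of $F_\mu(x)$ along it is at most $aq+D(v)\le\frac32D(v)$. So these vectors increase neither $q$ nor $\Lambda_x$.

Along $T-\mu$, the derivative of $q$ is at most $((kq+a-1)^2-q^2)/q$, and that of $F_\mu(x)$ is at most $aq$. With $q_0=2a/(1-k)$ and $\kappa=1-(1+k)^2/4>0$, every solution therefore satisfies
\begin{equation}\label{estimates}
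\dot q\le-\kappa q\ \text{ whenever }q\ge q_0,\qquad\text{and}\qquad\dot\Lambda_x\le2a^2q.
\end{equation}

\emph{Existence and uniqueness.} Fix a finite simplex of initial values and a time $t_0$. By \eqref{estimates}, $q$ and $\Lambda_o$ are bounded up to time $t_0$. Since $|b|\le aq+\Lambda_o$ on $\supp T$, all solutions remain in a fixed finite simplex.

To construct a solution, take a large ball $W$ around $o$, and move any mass of $T$ outside $W$ to $o$. The modified field is continuous on $\cP(W)$, and $c_v(\mu)=0$ when $\mu(v)=0$. So it has a solution in $\cP(W)$ by the Peano--Nagumo theorem. If $W$ is large enough, the preceding bounds show that the modification is never used before time $t_0$.

For two solutions $\mu,\nu$ in $\cP(W)$, we have
\[c_v(\mu)-c_v(\nu)=\chi_v(\mu)\big(\sqrt{\mu(v)}-\sqrt{\nu(v)}\big)+O(\|\mu-\nu\|_1).\]
In the derivative of $\|\mu-\nu\|_1$, the quantity $\sum_v\chi_v(\mu)|\sqrt{\mu(v)}-\sqrt{\nu(v)}|$ arises with a minus sign from the terms $-\delta_v$. The terms $T$ contribute at most the same quantity, up to $O(\|\mu-\nu\|_1)$. So this derivative is at most $O(\|\mu-\nu\|_1)$. By Gr\"onwall's lemma, solutions are unique and depend continuously on their initial values. In particular, the semiflow is equivariant.

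\emph{The retraction.} The set $\{q\le q_0\}$ is forward invariant, and on it $\dot\Lambda_v\le s:=2a^2q_0$. Put $r=(2a+2)q_0$ and
\[E(\mu)=\max_v\Big(\sqrt{\mu(v)}-\Big(1-\frac{\Lambda_v-r}{4s}\Big)_+\Big)_+,\qquad Y=\{\mu:\ q(\mu)\le q_0,\ E(\mu)=0\}.\]
If $\mu\in Y$ and $\mu(v)>0$, then $F_\mu(v)<r+4s$. Hence $Y\subseteq\cP_\rho$ for $\rho=2(r+4s)$.

Suppose that $q\le q_0$ and that the term of $E$ indexed by $v$ is positive. Then $\mu(v)>0$ and $\Lambda_v>r$, so $D(v)\ge(2a+1)q$. Thus $\chi_v=1$ and $T(v)=0$, and $\sqrt{\mu(v)}$ decreases at rate at least $1/2$. The term therefore decreases at rate at least $1/4$. Consequently, $E(\mu_t)\le(E(\mu_0)-t/4)_+$ along solutions in $\{q\le q_0\}$.

Define $\beta(\mu)$ by following \eqref{ode} first until $q\le q_0$, and then until $E=0$. Both stopping times are continuous, because $(q-q_0)_+$ and $E$ are continuous and decrease at a definite rate until they vanish. So $\beta$ is a continuous equivariant retraction. By \eqref{estimates}, $\int q\,dt\le q(\mu)/\kappa$ during the first stage, and the second stage lasts at most $4$. Hence
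\[F_{\beta(\mu)}\le F_\mu+q(\mu)+2a^2\big(q(\mu)/\kappa+4q_0\big),\]
which proves the assertion since $q(\mu)\ge1$.
\end{proof}

As a retract of $\cP_\rho$, the space $Y$ is a locally compact finite-dimensional ANR. The homotopy $\beta((1-t)\mu+t\delta_o)$ contracts it. It satisfies (Z2) with the metric $\|\mu-\nu\|_1+\|F_\mu-F_\nu\|_\infty$. Finally, Proposition \ref{retract} gives
\begin{equation}\label{control}
\supp\mu\subseteq B_r(x)\quad\Longrightarrow\quad\supp\beta(\mu)\subseteq B_{r+A_0(1+2r)+\rho}(x).
\end{equation}

\subsection{Directions at infinity}
The next lemma is the place where we need the error in \eqref{S2} to have an exponent smaller than $1$.

\begin{lemma}\label{scales}
There is $A\ge1$ with the following property. If $\gamma,\gamma'\in\cS$ are defined on $[0,t]$ and $f(s)=d(\gamma(s),\gamma'(s))$, then
\[f(L)\le f(0)+\frac Lt\,f(t)+AL^\theta\quad\text{for }1\le L\le t.\]
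\end{lemma}

\begin{proof}
Let $\varphi(s)=(f(s)-f(0))/s$. For $1\le s\le s'\le\min\{2s,t\}$, inequality \eqref{S2} gives $\varphi(s)\le\varphi(s')+5Cs^{\theta-1}$. Summing over $s=L,2L,4L,\dots$, we obtain $\varphi(L)\le\varphi(t)+5CL^{\theta-1}/(1-2^{\theta-1})$.
\end{proof}

For each vertex $v$, choose $\gamma_v\in\cS$ from $o$ to $v$, and write $v[t]=\gamma_v(t)$. For an integer $L\ge1$, write $u\approx_Lv$ if $|u|,|v|\ge L$ and $d(u[L],v[L])\le2AL^\theta$. Call two sequences $(u_i),(v_i)$ of vertices \emph{equivalent} if there are $t_i\to\infty$ with $t_i\le\min\{|u_i|,|v_i|\}$ and $d(u_i[t_i],v_i[t_i])=o(t_i)$.

\begin{lemma}\label{equivalence}
For sequences of vertices tending to infinity, the following holds.
\begin{enumerate}[(a)]
\item Equivalence is transitive.
\item $(u_i)$ and $(v_i)$ are equivalent if and only if, for each $L$, $u_i\approx_Lv_i$ for all large $i$.
\item If $t_i\to\infty$, $t_i\le|u_i|$, and $d(z_i,u_i[t_i])=o(t_i)$, then $(z_i)$ is equivalent to $(u_i)$. In particular, sequences at bounded distance are equivalent.
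\item Equivalence is preserved by $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{scales}, the sequence $t_i$ in the definition may be replaced by any smaller sequence tending to infinity. This gives (a). The same lemma gives the direct implication in (b). For the converse, let $t_i$ be integers tending to infinity slowly enough.

In (c) we have $|z_i|=t_i+o(t_i)$. By \eqref{S1}, the times $\min\{t_i,|z_i|\}$ witness the equivalence.

For (d), compare the paths $g\gamma_u$ and $\gamma_{gu}$. They start at distance $|go|$ and end at the same vertex. By \eqref{S1} and Lemma \ref{scales},
\[d\big(g(u[t]),(gu)[t]\big)\le2|go|+C+At^\theta\quad\text{for }1\le t\le|u|-|go|.\]
So the times $t_i-|go|$ witness the equivalence of $(gu_i)$ and $(gv_i)$.
\end{proof}

For each $\mu\in Y$, choose a vertex $\hat\mu\in\supp\mu$. Let $U_L$ be the set of pairs $(\mu,\nu)\in Y^2$ such that, for every integer $l$ with $1\le l\le L$,
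\[\|\mu-\nu\|_1<1/l\quad\text{or}\quad\hat\mu\approx_l\hat\nu.\]
The sets $U_L$ are symmetric and decreasing. Call two sequences $(\mu_i),(\nu_i)$ \emph{asymptotic} if, for each $L$, we have $(\mu_i,\nu_i)\in U_L$ for all large $i$.

If $(\hat\mu_i)$ is bounded, this means that $\|\mu_i-\nu_i\|_1\to0$. If $|\hat\mu_i|\to\infty$, it means that $(\hat\mu_i)$ and $(\hat\nu_i)$ are equivalent. This follows from Lemma \ref{equivalence}(b),(c), because $\|\mu-\nu\|_1<1$ implies $d(\hat\mu,\hat\nu)\le2\rho$. Passing to subsequences, we conclude that being asymptotic is transitive and $\Gamma$-invariant.

By transitivity, for each $L$ there is $L'$ with $U_{L'}\circ U_{L'}\subseteq U_L$. So the sets $U_L$ form a countable base of a uniform structure, which induces the given topology of $Y$. This structure is totally bounded. Indeed, the profiles with $|\hat\mu|<L$ lie in a compact set, and for the other profiles the tuple $(\hat\mu[1],\dots,\hat\mu[L])$ takes finitely many values.

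Let $\oY$ be the completion. It is compact and metrizable. Being locally compact and dense, $Y$ is open in $\oY$; put $\partial Y=\oY\setminus Y$. Each element of $\Gamma$ preserves asymptotic sequences, so it is uniformly continuous, and (Z4) holds. Condition (Z3) follows from the last assertion of Lemma \ref{equivalence}(c).

\subsection{Pushing off the boundary}
The function $N(\mu)=F_\mu(o)$ is proper on $Y$ and differs from $|\hat\mu|$ by at most $\rho$. It extends continuously to $\oY$ by $N=\infty$ on $\partial Y$. Consider the open set
\[\Omega=\{(\xi,t)\in\oY\times[1,\infty):N(\xi)>t+\rho\}.\]
Below, the implied constants depend only on $A,A_0,C$, and $\rho$.

\begin{lemma}\label{omega}
There is a map $\omega:\Omega\to\cP(V)$, locally continuous with values in a finite simplex, such that for $(\mu,t)\in\Omega$ with $\mu\in Y$, the support of $\omega(\mu,t)$ lies within distance $O(t^\theta)$ of $\hat\mu[t]$.
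\end{lemma}

\begin{proof}
Given $(\xi,t)\in\Omega$, put $L=\lfloor t\rfloor$. Choose an open neighborhood $W\times J\subseteq\Omega$ of $(\xi,t)$ with $J\subseteq(t-1,t+1)$ and $(W\cap Y)^2\subseteq U_L$. If $\mu,\nu\in W\cap Y$, then $\hat\mu\approx_L\hat\nu$ or $d(\hat\mu,\hat\nu)\le2\rho$. In both cases $d(\hat\mu[L],\hat\nu[L])=O(L^\theta)$; in the second case this follows from Lemma \ref{scales}.

Fix $\nu\in W\cap Y$, and assign the vertex $\hat\nu[L]$ to this neighborhood. By \eqref{S1}, it is within distance $O(s^\theta)$ of $\hat\mu[s]$ for all $\mu\in W\cap Y$ and $s\in J$. Define $\omega$ by combining the assigned Dirac measures with a locally finite partition of unity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\lambda(\xi,t)=\min\{1,(t+\rho+2-N(\xi))_+\}$. This function vanishes for $\xi\in\partial Y$. For $\xi\in\oY$ and $t\ge1$, put
\[r_t(\xi)=\begin{cases}\beta\big((1-\lambda)\,\omega(\xi,t)+\lambda\,\xi\big)&\text{if }N(\xi)>t+\rho,\\ \xi&\text{if }N(\xi)<t+\rho+1,\end{cases}\]
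where the term $\lambda\xi$ is omitted when $\lambda=0$. The two formulas agree on the overlap, since there $\lambda=1$ and $\beta(\xi)=\xi$. So $r$ is a continuous map $\oY\times[1,\infty)\to Y$.

We assert that $r_t\to\mathrm{id}$ uniformly as $t\to\infty$. Since $Y$ is dense, it suffices to show that $(r_{t_i}(\mu_i))$ and $(\mu_i)$ are asymptotic whenever $\mu_i\in Y$ and $t_i\to\infty$. The indices with $r_{t_i}(\mu_i)=\mu_i$ may be discarded, so we suppose that $(\mu_i,t_i)\in\Omega$. If $\lambda(\mu_i,t_i)>0$, then $\supp\mu_i$ is at bounded distance from $\hat\mu_i[t_i]$. By Lemma \ref{omega} and \eqref{control}, the support of $r_{t_i}(\mu_i)$ thus lies within distance $O(t_i^\theta)$ of $\hat\mu_i[t_i]$. The assertion follows from Lemma \ref{equivalence}(c).

Consequently, $H_0=\mathrm{id}$ and $H_\tau=r_{1/\tau}$ for $0<\tau\le1$ define a homotopy satisfying (Z1). For each $\varepsilon>0$, the identity of $\oY$ is $\varepsilon$-homotopic to a map that factors through the ANR $Y$. By Hanner's domination theorem \cite{Han}, $\oY$ is an ANR. It is contractible, because $H_1$ factors through the contractible space $Y$. Finally, $H_\tau$ maps $\oY$ to a compact subset of $Y$, and the diameters of its fibers tend uniformly to $0$ with $\tau$. By the $\varepsilon$-mapping theorem of dimension theory \cite{En}, $\dim\oY\le\dim Y<\infty$. Hence $\oY$ is an ER, and (Z1)--(Z4) hold.
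\end{proof}

\section{Classes of groups with $E\cZ$-structures}
In this section, we apply Theorem \ref{main} to the classes mentioned in the introduction.

A \emph{CB-group} is a group acting geometrically on a locally finite graph with convex balls \cite{CCG}. Systolic and weakly systolic groups are CB-groups, since they act on bridged and weakly bridged graphs \cite{ChOs}. A \emph{bucolic group} acts geometrically on a locally finite bucolic graph, that is, on a retract of a weak Cartesian product of weakly bridged graphs \cite{BCCGO}. A group is \emph{coarsely injective} if it acts geometrically, in the sense of Section \ref{s:def}, on an injective metric space.

\begin{corollary}\label{classes}
The following groups have $E\cZ$-structures:
\begin{enumerate}[(a)]
\item CB-groups, in particular weakly systolic groups;
\item bucolic groups;
\item coarsely injective groups;
\item hierarchically hyperbolic groups.
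\end{enumerate}
\end{corollary}

\begin{proof}
Graphs with convex balls and locally finite bucolic graphs have $G^2$-connected medians \cite{BCCV}. So (a) and (b) follow from Theorem \ref{main}(i). Every injective space has a conical bicombing that is equivariant under all isometries \cite[Proposition 3.8]{La}, so (c) follows from Theorem \ref{main}(ii). Hierarchically hyperbolic groups are coarsely injective \cite{HHP}, which gives (d).
\end{proof}

Helly graphs have connected medians \cite{BaCh}. Hence Theorem \ref{main} also gives a common proof of the known results for systolic, Helly, and CAT(0) groups, and for mapping class groups.

For a torsion-free group, the action on $Y$ is free, and we obtain a $\cZ$-structure in the original sense of \cite{Be}. The results of that paper then give the Bestvina--Mess formulas:

\begin{corollary}
Let $\Gamma$ be a nontrivial torsion-free group as in Theorem \ref{main}. Then $\dim\partial Y=\operatorname{cd}\Gamma-1$, and $H^{j}(\Gamma;\mathbb Z\Gamma)$ is isomorphic to the reduced \v Cech cohomology of $\partial Y$ in degree $j-1$.
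\end{corollary}

\section{Conclusion}
We showed that the convexity of median functions is enough to attach a finite-dimensional boundary to a group. For graphs, the only inputs are the step-$p$ convexity of \cite{BCCV} and the finiteness of the number of germs. No description of flats or of disk diagrams is needed.

We did not try to optimize the exponent $15/16$ in Theorem \ref{joint}. \emph{Can the error in \eqref{S2} be bounded by a constant?} This would imply that every group acting geometrically on a graph with $G^p$-connected medians is semihyperbolic.

Helly, bucolic, and weakly bridged graphs are all weakly modular. However, Theorem \ref{main} does not cover weakly modular graphs in general, and we do not know \emph{whether every group acting geometrically on a weakly modular graph has an $E\cZ$-structure}. It would suffice to bound, for weakly modular graphs of bounded degree, the least $p$ for which the medians are $G^p$-connected.

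\end{document}
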